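\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{The sharp threshold for spanning trees of large maximum degree in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if $\log n\ll\Delta\ll n/\log n$, then $p=\Delta\log\Delta/n$ is a sharp threshold for $G(n,p)$ to contain all $n$-vertex trees of maximum degree at most $\Delta$ simultaneously. Equivalently, if $\log n\log\log n\ll np\ll n$, then with high probability the largest $\Delta$ for which $G(n,p)$ contains all these trees is $(1+o(1))np/\log(np)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

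Let $G(n,p)$ be the random graph on $n$ vertices in which each pair forms an edge independently with probability $p$. Erd\H{o}s and R\'enyi \cite{ER} showed that this graph becomes connected, and so acquires a spanning tree, at $p=(1+o(1))\log n/n$. By a theorem of Koml\'os and Szemer\'edi \cite{KS}, the same density gives a spanning path. It is far from giving a spanning star, and one is led to ask how the required density grows with the degrees of the tree.

\begin{defin}
Let $\TT(n,\Delta)$ be the family of trees with $n$ vertices and maximum degree at most $\Delta$. A graph is \emph{$\TT(n,\Delta)$-universal} if it contains a copy of every member of $\TT(n,\Delta)$.
\end{defin}

For constant $\Delta$, Montgomery \cite{Mon} confirmed a conjecture of Kahn by proving that $G(n,C_\Delta\log n/n)$ is $\TT(n,\Delta)$-universal with high probability. Earlier, Hefetz, Krivelevich and Szab\'o \cite{HKS} had found the sharp threshold for two classes of bounded degree trees. For recent work on tree universality in sparse random graphs see Cohen Antonir, Lichev and Zhukovskii \cite{CLZ}.

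Less is known when $\Delta$ grows with $n$. Krivelevich \cite{Kri} showed that a single given tree from $\TT(n,\Delta)$ is likely to appear once $np\ge\max\{(40/\eps)\Delta\log n,n^{\eps}\}$, which is tight up to a constant factor for $\Delta=n^{\Omega(1)}$. The theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP} implies that $np\ge C\Delta\log n$ always suffices for a single tree. The problem of finding all the trees at once was studied by Johannsen, Krivelevich and Samotij \cite{JKS}, who obtained universality for $\Delta\ge\log n$ and $p\ge C\Delta n^{-1/3}\log n$. Ferber, Nenadov and Peter \cite{FNP} obtained it for $p\gg\Delta^{12}n^{-1/2}\log^3n$. Both bounds exceed those for a single tree by a power of $n$.

A lower bound comes from an observation made in \cite{Kri}: the non-leaves of a spanning tree form a dominating set. Some trees in $\TT(n,\Delta)$ have only about $n/\Delta$ non-leaves, whereas a dominating set of $G(n,p)$ typically needs about $\log(np)/p$ vertices. Our result is that this obstruction determines the threshold for universality, including the leading constant.

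\begin{thm}\label{main}
Let $0<\eps<1$ be fixed and let $\log n\ll\Delta\ll n/\log n$. Then
\[
\lim_{n\to\infty}\pr\big(G(n,p)\text{ is $\TT(n,\Delta)$-universal}\big)=
\begin{cases}
1&\text{if } p\ge(1+\eps)\Delta\log\Delta/n;\\
0&\text{if } p\le(1-\eps)\Delta\log\Delta/n.
\end{cases}
\]
\end{thm}

To our knowledge the upper bound is new even for a single tree, where for $\Delta=n^{o(1)}$ it improves the order of magnitude as well. The range of $\Delta$ is close to best possible. For $\Delta\gg n/\log n$ the formula exceeds $1$, and for $\Delta\ll\log n/\log\log n$ it falls below the connectivity threshold. We do not determine the threshold for $\Delta=O(\log n)$, where Theorem \ref{main} shows only that $np\gg\log n\log\log n$ suffices.

Our approach resembles in two respects the one used by Alon and Krivelevich \cite{AK} for the path cover number of sparse random graphs, from which we borrow the formulation in terms of virtual edges. They isolate the few vertices that spoil expansion, and turn those of degree one into endpoints of paths. They then force a spanning structure through a matching of virtual edges, and substitute a path for each virtual edge. Here the problematic vertices are those which the parents of the leaves fail to dominate, and we give each of them a leaf of its own. The main difficulty is that the depth of the tree may be no larger than the diameter of the graph, which leaves very little room to steer the tree towards a given vertex. Trees with long bare paths are completed through a virtual matching.

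Section \ref{sec:pre} collects notation and tools, and Theorem \ref{main} is proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

Logarithms are natural, and $f\ll g$ means $f=o(g)$. For a set $U$ of vertices of a graph, $\Gamma(U)$ is the set of all vertices with a neighbour in $U$; it may intersect $U$. In a rooted tree, a \emph{leaf} is a non-root vertex without children, and a \emph{leaf parent} is the parent of a leaf. A \emph{downward path} goes from parent to child at every step. A \emph{branch} is a subtree formed by a vertex (its root), some of the children of that vertex, and all their descendants. A \emph{partial embedding} of a tree $T$ in a graph is an injective map $\varphi$ from a subset of $V(T)$ which sends edges to edges. The vertices in its image are \emph{used}.

Quantities that tend to infinity are treated as integers where this is harmless. We need the following results.

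\begin{lemma}\label{chernoff}
{\em (Tail bounds, see e.g. \cite{AS}, Appendix A)} If $X$ is a sum of independent indicators and $\mu=\ex X$, then $\pr(X\le\mu/2)\le e^{-\mu/8}$, $\pr(X\ge2\mu)\le e^{-\mu/3}$, and $\pr(X\ge x)\le(e\mu/x)^x$ for all $x>0$.
\end{lemma}

\begin{lemma}\label{lll}
{\em (Local Lemma, see e.g. \cite{AS}, Chapter 5)} Suppose that each of finitely many events has probability at most $q$, and is mutually independent of all but at most $x$ of the others. If $eq(x+1)\le1$, then with positive probability none of the events occurs.
\end{lemma}

\begin{lemma}\label{haxell}
{\em (Haxell \cite{Hax95})} Let $\mathcal H_y$, $y\in Y$, be finite families of sets of size at most $b$. Suppose that, for every non-empty $U\subseteq Y$, every set which meets all members of $\bigcup_{y\in U}\mathcal H_y$ has more than $(2b-1)(|U|-1)$ elements. Then one can choose pairwise disjoint sets, one from each $\mathcal H_y$.
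\end{lemma}

\begin{lemma}\label{char}
{\em (see M\"uller and Schlage-Puchta \cite{MS}, Theorem 1 and Section 2.2)} Let $N$ be large. If $\chi$ is an irreducible character of the symmetric group $S_N$ and $\tau\in S_N$ has at most $3N/4$ fixed points, then $|\chi(\tau)|\le\chi(1)^{1-1/(50\log N)}$. Moreover, the sum of $\chi(1)^{-2}$ over all irreducible characters with $\chi(1)>1$ is $o(1)$.
\end{lemma}

\begin{lemma}\label{branch}
If a rooted tree has at least $x\ge1$ marked leaves, then it has a branch with between $x$ and $2x$ marked leaves.
\end{lemma}

\begin{proof}
Take a lowest vertex with at least $x$ marked leaves among its proper descendants. The subtree of each of its children has at most $x$ marked leaves. Add these subtrees one by one until the total reaches $x$.
\end{proof}

The last lemma is a form of the extension argument of Feldman, Friedman and Pippenger \cite{FFP,FP} and of Haxell \cite{Hax01}. Given a set $X$ of vertices of a graph, an \emph{arc} is an ordered pair $(v,w)$ of adjacent vertices with $w\in X$. We call $v$ its \emph{tail} and $w$ its \emph{head}. The tail may be any vertex of the graph.

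\begin{lemma}\label{safe}
Suppose that $|\Gamma(U)\cap X|\ge q|U|$ for every vertex set $U$ with $|U|\le2u$, and that $|\Gamma(U)\cap X|\ge s+2qu$ whenever $|U|\ge u$. Then there is a family of sets of arcs, called \emph{safe} sets, with the following properties. The arcs of a safe set have distinct heads. The empty set is safe, and so is every subset of a safe set. If $S$ is safe, $|S|<s$, and $v$ is the tail of fewer than $q$ arcs of $S$, then an arc with tail $v$ can be added to $S$ so that it remains safe.
\end{lemma}

\begin{proof}
Let $S$ be a set of arcs with distinct heads, in which each vertex $v$ is the tail of $d_S(v)\le q$ arcs. Let $X_S$ be the set of vertices of $X$ that are not heads in $S$, and put
\[
f_S(U)=|\Gamma(U)\cap X_S|-\sum_{v\in U}(q-d_S(v)).
\]
Call $S$ safe if $f_S(U)\ge0$ whenever $|U|\le2u$. The empty set is safe, and deleting an arc does not decrease $f_S$.

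Now let $S$ and $v$ be as in the statement. Call $U$ tight if $|U|\le2u$ and $f_S(U)=0$. Since $|S|<s$, tight sets have fewer than $u$ vertices. As $f_S$ is submodular, the union of two tight sets is therefore tight. So the union $U_0$ of all tight sets not containing $v$ is tight. The inequality $f_S(U_0\cup\{v\})\ge0$ gives a neighbour $w\in X_S\setminus\Gamma(U_0)$ of $v$. Adding $(v,w)$ lowers $f_S(U)$ by at most one, and does so only if $v\notin U$ and $w\in\Gamma(U)$. No such $U$ is tight.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

By monotonicity it is enough to consider $p=(1\pm\eps)\Delta\log\Delta/n$, and then $p=o(1)$.

For the lower bound, take a tree in $\TT(n,\Delta)$ with $x=\lceil(n-2)/(\Delta-1)\rceil$ non-leaves. If $p=(1-\eps)\Delta\log\Delta/n$ then $(1-p)^x\ge\Delta^{-1+\eps/2}$. The expected number of dominating sets of size $x$ is thus at most
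\[
(en/x)^x\exp\big(-(n-x)\Delta^{-1+\eps/2}\big)\le\exp\big(O(x\log\Delta)-\Omega(x\Delta^{\eps/2})\big)=o(1),
\]
and with high probability this tree does not appear.

For the upper bound, write $d=np$ and $\lambda=\log d$, so that $\lambda=(1+o(1))\log\Delta$. After decreasing $\eps$ and increasing $\Delta$, we may assume that
\[
0<\eps<1/2,\qquad p=o(1),\qquad \Delta=(1-\eps)d/\lambda\gg\log n .
\]
From now on $n$ is sufficiently large.

\medskip
\textbf{Proof outline:} We fix a typical $G\sim G(n,p)$ and embed an arbitrary $T\in\TT(n,\Delta)$ deterministically. Suppose first that $T$ has many leaves. We split it into two subtrees and embed the first, except for a set of leaves, which are to be attached at the end by Hall's theorem. Every set of $(1+\eps/2)\lambda/p$ vertices dominates all but $O(n/\Delta)$ vertices of $G$. It follows that the obstacles to Hall's condition are confined to a set $Y$ of size $O(n/\Delta)$. This is the only place where the constant in the threshold matters.

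We then embed the second subtree so that every vertex of $Y$ can take the place of a leaf of its own. This is done in Section \ref{sec:anchor}, using properties of $G$ proved in Section \ref{sec:prop}. The embedding proceeds in stages, and stage $h$ uses paths of length about $h$ to shrink the remaining obstacle by a factor of slightly more than $\Delta$.

As in \cite{Kri}, a shortage of leaves is compensated by long bare paths. In Section \ref{sec:virtual} we build a matching of virtual edges, which can be replaced by paths of equal length that absorb any set of vertices of the right size. The parts are put together in Section \ref{sec:embed}.

\subsection{Properties of $G$}\label{sec:prop}

Set
\begin{gather*}
\beta=\lambda^{1/20},\qquad D=\frac d\beta,\qquad k=\frac{(1+\eps/2)\lambda}{p},\qquad m=\frac{10\lambda}{\eps p},\qquad m_0=\frac{\sqrt\beta}{p},\\
\eta=\frac{\eps}{2000},\qquad t=400\lceil\log n\rceil,\qquad N=\frac{\eta n}{t}.
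\end{gather*}
Note that $\beta\to\infty$, that $D\ge\beta^{19}\Delta\gg\log n$, and that $n/\Delta\le m=O(n/\Delta)=o(N)$.

For $h\ge1$ define the real numbers
\[
a_h=\frac{n}{(\beta\Delta)^h},\qquad y_h=\frac{n}{(\beta^4\Delta)^h},
\]
and let $H$ be the least $h$ with $y_h<1$. Then $2\le H\le\log n$ and $H=O(\log n/\lambda)$. Divide $\{2,\dots,H\}$ into three intervals, of which the last two may be empty: $J_1$ consists of the $h<\beta$, $J_2$ of those with $\beta\le h<\lambda$, and $J_3$ of the rest. Put $b_1=\beta$, $b_2=\lambda$ and $b_3=\log n$. For $h\in J_i$ we have
\begin{equation}\label{eq:scales}
h\le b_i,\qquad 3b_i\le\beta^h,\qquad \Delta a_h=\beta^{3h-4}y_{h-1}\ge\beta^hy_{h-1}\ge\beta^h,\qquad \frac{n}{D^h}\le\beta^{-15h}y_h .
\end{equation}
For $i=3$ the second inequality uses $e^\lambda=d\gg\log n$.

Let $G\sim G(n,p)$ have vertex set $V$, and generate it so that it contains two independent copies $G_1,G_2$ of $G(n,p/2)$. We write $\Gamma$ for neighbourhoods in $G$, and $\Gamma_1$ for neighbourhoods in $G_1$. Fix in advance a partition $V=W\cup R_0\cup\dots\cup R_6$ with $|R_i|=\eta n$ for every $i$.

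\begin{lemma}\label{properties}
The following statements hold with high probability.
\begin{enumerate}[label=\textbf{(P\arabic*)}]
\item\label{P1} Any two disjoint sets of sizes $k$ and $m$ are joined by an edge of $G$. In particular, so are any two disjoint sets of size $m$.
\item\label{P2} If $|U|\le2m_0$, then $|\Gamma_1(U)\cap X|\ge4D|U|$ for every part $X$ of the partition. If $|U|\ge m_0$, then $|\Gamma_1(U)|\ge(1-2/\beta)n$.
\item\label{P3} $R_6$ can be divided into $30t$ sets of size $N/30$, called \emph{matchmakers}, such that $|\Gamma_1(U)\cap Z|\ge|U|$ for every matchmaker $Z$ and every $U\subseteq V$ with $|U|\le m$.
\item\label{P4} If $|A|\ge a_2$ and $|Y|\ge y_1$, then more than $m$ vertices of $R_0$ have a neighbour in $A$ and at least $\beta$ neighbours in $Y$.
\item\label{P5} Let $h\in J_i$, $|A|\ge a_h$ and $y_h\le|Y|\le y_{h-1}$. Then $G[R_i]$ contains more than $3b_i|Y|$ vertex disjoint paths, with $h-1$ vertices each, which start in $\Gamma(A)$ and end in $\Gamma(Y)$.
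\end{enumerate}
In \ref{P4} and \ref{P5} the sets $A,Y\subseteq V$ may meet each other and any of the parts.
\end{lemma}

\begin{proof}
\ref{P1}. Since $en/k\le d$ and $k\le m$, the probability of failure is at most $d^{k+m}e^{-pkm}=\exp(\lambda(k-\eps m/2))=o(1)$.

\medskip\noindent\ref{P2}. If $|U|=u\le1/p$, then each vertex of $X\setminus U$ lies in $\Gamma_1(U)$ independently, with probability at least $pu/4$. So $|\Gamma_1(U)\cap X|\ge\eta du/10\ge4Du$, except with probability $e^{-\eta du/40}$. As $d\gg\log n$, a union bound over all such $U$ applies. If $1/p<|U|\le2m_0$, a subset of size $1/p$ already has $\eta n/10\ge8Dm_0$ neighbours in $X$.

The probability that $G_1$ has no edge between some two disjoint sets of sizes $m_0$ and $n/\beta$ is at most $(e\beta)^{2n/\beta}\exp(-n/(2\sqrt\beta))=o(1)$. Since $m_0\le n/\beta$, this gives the second statement.

Observe that, given \ref{P2}, Lemma \ref{safe} applies to $G_1$ and to each part $X$, with $q=4D$, $u=m_0$ and $s=|X|-o(n)$.

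\medskip\noindent\ref{P3}. With high probability every vertex of $G_1$ has degree at most $d$, and has at least $\eta d/4$ neighbours in $R_6$. Also, with $C=10e^3/\eps$, the probability that some set of $x\le2m$ vertices spans at least $C\lambda x$ edges is at most
\[
\sum_{x\le2m}\Big(\frac{en}{x}\Big)^x\Big(\frac{x}{2e^2m}\Big)^{C\lambda x}\le\sum_{x\ge1}\Big(\frac{en}{2md^2}\Big)^x=o(1).
\]
Fix $G_1$ with these properties. As in \cite{HKS}, we split $R_6$ using the Local Lemma. Divide $R_6$ into blocks of size $30t$, and distribute each block among $30t$ classes by an independent random bijection. The number of neighbours of a given vertex in a given class is a sum of independent indicators with mean at least $\mu=\eta d/(120t)\gg\lambda$. It is therefore below $\mu/2$ with probability $d^{-\omega(1)}$. Each such event shares a block with at most $(30td)^2\le d^4$ others, so by Lemma \ref{lll} all of them can be avoided.

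If now $|U|\le m$ and $|\Gamma_1(U)\cap Z|<|U|$ for a class $Z$, then $U\cup(\Gamma_1(U)\cap Z)$ has at most $2|U|$ vertices and spans at least $\mu|U|/4$ edges, which is impossible.

\medskip
For the last two properties we fix $G_1$ satisfying \ref{P2} and expose $G_2$.

\medskip\noindent\ref{P4}. We may assume that $|A|=\lceil a_2\rceil\le m_0$ and $|Y|=\lceil y_1\rceil\le m$. Let $x=D|A|$, so that $x\ge\beta^{17}n/\Delta\gg m$. By \ref{P2} we can choose $x$ vertices in $(\Gamma_1(A)\cap R_0)\setminus Y$. Since $py_1\ge\beta^{16}$, each of them has fewer than $\beta$ neighbours in $Y$ in the graph $G_2$ with probability at most $\exp(-\beta^{16}/16)$, independently. The probability that this happens to at least half of them is at most $2^x\exp(-x\beta^{16}/32)$. There are at most $n^{|A|}d^{|Y|}\le e^{2x}$ pairs $(A,Y)$, so the union bound applies.

\medskip\noindent\ref{P5}. Let $y=|Y|$ and $g=200(b_i+\log(en/y))$. Then $g=O(\log n)$, so $g\le D$. Also $g\le200(\beta^h+h\lambda)\le\beta^{h+19}$. By passing to a subset we may assume that $A$ has size $a=\min\{\lceil a_h\rceil,y\}$, which is at least $y_h$. Put
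\[
f=\min\{\lceil1/(py)\rceil,D^{h-2}\},\qquad x=\max\{gy,\,g/(pf)\}.
\]
We claim that $x\le Da$. Indeed, $gy\le Dy$, and $gy\le\beta^{h+19}y_{h-1}\le Da_h$ by \eqref{eq:scales}. If $g/(pf)>gy$ then $f=D^{h-2}$, and \eqref{eq:scales} gives $g/(pf)\le Dg\cdot n/D^h\le Dy_h$.

Use Lemma \ref{safe} to grow $x$ disjoint trees in $G_1[R_i]$, each rooted at a neighbour of $A$ and having $f$ vertices at depth $h-2$. Each vertex of $A$ supplies at most $D$ roots, and each tree has $\lceil f/D^j\rceil$ vertices at depth $h-2-j$, with at most $D$ children per vertex. Thus no vertex is the tail of more than $2D$ arcs. There is enough room, since the total number of vertices is at most
\[
x(2f+h)\le2g/p+(h+2)D(a_h+1)=o(n).
\]
Here we used $g\ll d$, $Da_h\le\beta^{-h}n$ and $HD=O(n/\beta)$.

Discard the at most $y\le x/2$ trees that meet $Y$. Each of the others has an edge of $G_2$ between its last level and $Y$ with probability at least $\frac13\min\{1,pfy\}$, independently. The expected number of trees with such an edge is at least $gy/6$. Hence there are at least $gy/12>3b_iy$ of them, except with probability $e^{-gy/48}\le(en/y)^{-4y}$, and each contains a path as required. As $a\le y$, there are at most $(en/y)^{2y}$ pairs $(A,Y)$. Summing over $y$ and $h$, the probability of failure is at most $Hn(en)^{-2}=o(1)$.
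\end{proof}

From now on \ref{P1}--\ref{P5} are assumed, and safe sets are those given by Lemma \ref{safe} for $X=W$. A partial embedding of a tree is \emph{safe} if it comes with a safe set $S$ whose heads are exactly the used vertices of $W$, and whose arcs are images of edges of the tree. To embed a vertex \emph{greedily} is to add to $S$ an arc leaving the image of its parent, keeping $S$ safe, and to map the vertex to the head of this arc.

Whenever we do this, $S$ will have at most $(1-10\eta)n=|W|-3\eta n$ arcs, at most $\Delta+1$ of them with a common tail. A greedy step is therefore always possible. We can also make connections, as in the extendability method of Glebov, Johannsen and Krivelevich (see \cite{Mon}, Section 3).

\begin{lemma}\label{connect}
Let $S$ be a safe set of at most $(1-10\eta)n$ arcs, at most $D$ of them with a common tail. Let $1\le j\le\lceil\log n\rceil$, and let $A,B\subseteq V$ have size at least $m/D^j$. Then there are $a\in A$, $b\in B$ and a path $v_1\dots v_{2j}$ in $G[W]$, avoiding the heads of $S$, such that $S$ remains safe when the arcs
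\[
a\to v_1\to\dots\to v_j\qquad\text{and}\qquad b\to v_{2j}\to\dots\to v_{j+1}
\]
are added to it.
\end{lemma}

\begin{proof}
Using Lemma \ref{safe}, grow $j$ levels of arcs out of $A$, with $\lceil m/D^{j-i}\rceil$ heads in level $i$ and at most $D$ children per vertex. Do the same from $B$. This takes $O(m+j)=o(n)$ arcs, and no vertex becomes the tail of more than $4D$ arcs. The two last levels are disjoint, so by \ref{P1} an edge joins them. Keep only the new arcs that lead to its ends.
\end{proof}

\subsection{Anchoring the exceptional vertices}\label{sec:anchor}

Given a partial embedding, a leaf of the tree can \emph{anchor} a vertex $y\in V$ if $y$ is adjacent to the image of its parent. A set $Y$ is \emph{anchored} if its vertices are assigned distinct leaves that can anchor them. We do not ask for the leaf to be mapped to $y$, and $y$ is free to be used elsewhere in the embedding. Thus $Y$ is never removed from the graph, and it cannot damage expansion.

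In a rooted tree with marked leaves, a \emph{leg} is a downward path which avoids the root and ends in a marked leaf. Its \emph{base} is the parent of its first vertex, and its \emph{subtree} consists of its first vertex and all descendants of that vertex. Legs are \emph{independent} if their subtrees are disjoint.

\begin{lemma}\label{legs}
Let $2\le h\le H$. Let $F$ be a rooted tree of maximum degree at most $\Delta$ with at least $n/(3^h\Delta)$ marked leaves, at most $\beta$ of them with a common parent. Then $F$ contains
\begin{enumerate}[label=(\roman*)]
\item at least $3\Delta a_h$ independent legs with $h$ vertices each, or
\item at least $3\Delta a_h$ disjoint legs with $2h+1$ vertices each.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell=2h+1$, $x_1=n/(3^h\Delta)$, $x_2=x_1/(4\beta)$, and $x_{j+1}=x_j/(4\Delta)$ for $j\ge2$. Then
\[
x_h\ge12^{-h}\beta^{h-1}\Delta a_h\ge6\ell\Delta a_h\ge1 .
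\]
We show by induction on $j\le h$ that there are at least $x_j$ disjoint legs with $j$ vertices. For $j=1$ take the marked leaves. For $j<h$, the legs found have at least $4x_{j+1}$ distinct bases, so at least $2x_{j+1}$ bases other than the root. Keep one leg for each of these bases. Join each kept leg to the kept leg containing its base, if there is one. This defines a forest on the kept legs, so at least half of them are pairwise non-adjacent in it. Extending these legs by their bases completes the induction.

Now take $x\ge x_h$ disjoint legs with $h$ vertices. The ancestor relation between their first vertices makes them the nodes of a rooted forest. Its childless nodes are independent legs, so (i) holds if there are at least $x/(2\ell)$ of them. Otherwise the forest splits into fewer than $x/(2\ell)$ downward paths, and hence contains at least $x/(2\ell)$ disjoint downward paths of $\ell$ nodes.

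For each of these, take the path in $F$ from the first vertex of its first leg to the leaf of its last leg. This path has at least $\ell$ vertices. For each vertex on it, the nearest first vertex at or above it belongs to one of these $\ell$ legs. The paths are therefore disjoint, and their last $\ell$ vertices give (ii).
\end{proof}

The next lemma is the main step of the proof.

\begin{lemma}\label{anchor}
Let $T'$ be a branch of a rooted tree $T\in\TT(n,\Delta)$, with at least $9m$ marked leaves, at most $\beta$ of them with a common parent. Let $\varphi$ be a safe partial embedding of $T$ which avoids $R_0\cup\dots\cup R_3$ and embeds the root of $T'$, but no other vertex of $T'$. Suppose that $T'$ and the domain of $\varphi$ together have at most $(1-10\eta)n$ vertices. Then for every $Y\subseteq V$ with $|Y|\le m$ we can extend $\varphi$ to $T'$, using only vertices of $W\cup R_0\cup\dots\cup R_3$, so that $Y$ is anchored by marked leaves.
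\end{lemma}

\begin{proof}
Let $B_1=T'$. For $1\le h\le H$, use Lemma \ref{branch} to choose a branch $B_{h+1}$ of $B_h$ with between one third and two thirds of its marked leaves. This is possible because $m\ge n/\Delta\ge\beta^{4(H-1)}\ge3^H$. Let $F_h$ be $B_h$ without the non-root vertices of $B_{h+1}$. Then $F_h$ has at least $9m/3^h\ge n/(3^h\Delta)$ marked leaves.

We deal with $F_h$ in stage $h$, at the start of which its root is already embedded. A vertex is deleted from $Y$ as soon as it is assigned a leaf, so that $Y$ always denotes the set of vertices not yet anchored. The safe set $S$ only grows. Besides images of tree edges, it receives at most one arc leaving each anchored vertex.

\medskip\noindent\emph{Stage 1.} Embed $F_1$ from the top down. Suppose that we reach a non-root vertex $v$ with marked children in $F_1$. We look for an unused vertex of $R_0$ which is adjacent to the image of the parent of $v$ and has at least $\beta$ neighbours in $Y$. If there is one, we map $v$ to it, and assign all marked children of $v$ in $F_1$ to distinct such neighbours. If there is none, we say that $v$ fails. The vertices that fail, and all other vertices of $F_1$, are embedded greedily.

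At most $m$ marked leaves are assigned, and at most $\beta\le m$ are children of the root. So at least $m/\beta$ vertices fail, and they have at least $m/(\beta\Delta)\ge a_2$ parents. At most $m$ vertices of $R_0$ are used. If $|Y|\ge y_1$ at the end, then \ref{P4} gives a vertex of $R_0$ that was available when some $v$ failed, a contradiction. Hence $|Y|<y_1$ after stage 1.

\medskip
The remaining stages are grouped into phases, phase $i$ consisting of the stages $h\in J_i$. We show that a phase which begins with stage $h_0$ and with $|Y|<y_{h_0-1}$, and whose last stage is $h_1$, ends with $|Y|<y_{h_1}$. Since $y_H<1$, the set $Y$ is then empty after the last phase, and we finish by embedding $B_{H+1}$ greedily.

During phase $i$ some independent legs will be \emph{postponed}: their bases are embedded, but their subtrees wait until the end of the phase. A \emph{link} for $y\in Y$ consists of a postponed leg, with $j$ vertices say, and a path of $j-1$ vertices in $G[R_i]$ which starts at a neighbour of the image of its base and ends at a neighbour of $y$. We regard the link as a set of $j$ elements, namely the leg and the vertices of the path. For $U\subseteq Y$, let $c(U)$ be the least size of a set meeting all links for all vertices of $U$. The function $c$ is monotone and subadditive, and it does not decrease when more legs are postponed. We ensure that, after stage $h$,
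\begin{equation}\label{eq:inv}
c(U)\ge(3b_i-h)|U|\qquad\text{for every }U\subseteq Y\text{ with }|U|\ge y_h .
\end{equation}
For $h=h_0-1$ this is vacuous. In stage $h$ we apply Lemma \ref{legs} to $F_h$ and proceed according to the outcome.

\medskip\noindent\emph{Outcome (i).} Discard the leg whose subtree contains the root of $B_{h+1}$, if there is one. Postpone the remaining legs, of which there are at least $2\Delta a_h$, and embed the rest of $F_h$ greedily.

For $|U|\ge y_{h-1}$, inequality \eqref{eq:inv} follows from the previous stage. So let $y_h\le|U|\le y_{h-1}$, and let $Z$ be any set of at most $3b_i|U|$ legs and vertices. By \eqref{eq:scales} we have $|Z|\le\beta^hy_{h-1}\le\Delta a_h$. At least $\Delta a_h$ of the new legs thus lie outside $Z$, and they have at least $a_h$ bases. Apply \ref{P5} to the images of these bases and to $U$. One of the resulting paths avoids $Z$, and it gives a link that avoids $Z$. Hence $c(U)>3b_i|U|$.

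\medskip\noindent\emph{Outcome (ii).} Put $z=3b_i-h+1$. Let $U_0$ be a maximal subset of $Y$ with $c(U_0)<z|U_0|$, or the empty set if there is none. By the previous stage $|U_0|<y_{h-1}\le\Delta a_h$. By maximality and subadditivity, $c(U)\ge z|U|$ for all $U\subseteq Y\setminus U_0$.

We anchor almost all of $U_0$, by an argument in the spirit of the covering lemmas of \cite{Mon}. Embed $F_h$ from the top down. On reaching the first vertex of one of the given legs, look for a path as in Lemma \ref{connect} with $j=h$, where $a$ is the image of the base and $b$ is a vertex of $U_0$ not yet anchored. If there is one, add its arcs to $S$, map the first $2h$ vertices of the leg onto it, and assign the leaf of the leg to $b$. If there is none, the leg fails. All other vertices are embedded greedily.

At least $\Delta a_h$ legs fail, and they have at least $a_h\ge m/D^h$ bases. Suppose that at least $m/D^h$ vertices of $U_0$ remain unanchored. Then Lemma \ref{connect}, applied at the end of the stage, gives a path from the image of the base of a failed leg to one of them. Since subsets of safe sets are safe, this path was available when the leg failed, a contradiction.

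So fewer than $m/D^h$ vertices of $U_0$ remain in $Y$. By \eqref{eq:scales} we have $zm/D^h\le y_h$. Every $U\subseteq Y$ with $|U|\ge y_h$ therefore satisfies
\[
c(U)\ge c(U\setminus U_0)\ge z\big(|U|-m/D^h\big)\ge(z-1)|U|,
\]
which is \eqref{eq:inv}.

\medskip\noindent\emph{The end of the phase.} Let $U_0$ now be a maximal subset of $Y$ with $c(U_0)<2b_i|U_0|$, or the empty set if there is none. Since $h_1\le b_i$, inequality \eqref{eq:inv} gives $|U_0|<y_{h_1}$. Every $U\subseteq Y\setminus U_0$ has $c(U)\ge2b_i|U|$, and every link has at most $b_i$ elements. By Lemma \ref{haxell} there are pairwise disjoint links, one for each $y\in Y\setminus U_0$.

No vertex of $R_i$ has been used so far. For each chosen link, map its leg without the leaf onto its path, and assign the leaf to $y$. Then embed the rest of the postponed subtrees greedily. The phase ends with $Y=U_0$, as required.
\end{proof}

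\subsection{The virtual matching}\label{sec:virtual}

Hyde, Morrison, M\"uyesser and Pavez-Sign\'e \cite{HMMP} completed spanning trees by combining a chain of perfect matchings with a network that realises every permutation, and optimal linking systems in random graphs are the subject of \cite{CLZ}. We use the same plan with a network of depth $O(\log n)$. To keep the paper self-contained we construct one, and analyse it by the character method of Diaconis and Shahshahani \cite{DS}.

\begin{lemma}\label{virtual}
With high probability there are a set $\Lambda\subseteq R_4\cup R_5\cup R_6$, which meets at most $10t+60$ matchmakers, and a set $M=\{x_1x_1',\dots,x_Nx_N'\}$ of disjoint pairs in $\Lambda$, with the following property. Every set $\Lambda'\supseteq\Lambda$ of size $(11t+2)N$ can be partitioned into $N$ paths of $G$ with $11t+2$ vertices each, the $i$th of which joins $x_i$ to $x_i'$.
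\end{lemma}

\begin{proof}
Fix $G_1$ satisfying \ref{P2} and \ref{P3}. Let $V_0$ be a union of $30$ matchmakers, and divide $R_5$ into sets $U_1,\dots,U_t$ of size $N$. Let $K=2^{30}$ and $\nu=N/2$. We construct disjoint layers $V_1,\dots,V_t$ of size $N$.

Given $V_{j-1}$, expose $G_2$ between $V_{j-1}$ and $U_j$, and thin it at random to edge probability $K/N\le p/2$. None of these pairs was exposed before. By Lemma \ref{chernoff}, with probability $1-e^{-\Omega(N)}$ this bipartite graph has at most $2KN$ edges, and has at least $KN/8$ edges between any two $\nu$-sets on opposite sides. We condition on this at every step. With each layer labelled by $[N]$ in increasing order, the $t$ graphs are still independent, identically distributed, and invariant under permutations of their first side.

Choosing edges one at a time, we find at least $(KN/8)^\nu/\nu!\ge(K/4)^\nu$ matchings with $\nu$ edges. There are at most $16^\nu$ pairs of $\nu$-sets, so some pair spans at least $(K/64)^\nu$ perfect matchings. Choose such a pair uniformly at random, and let $F_j$ be the graph it spans. Use Lemma \ref{safe} with $X=R_4$ to give each of the other $\nu$ vertices of $V_{j-1}$ a new neighbour of its own in $R_4$; over all steps this takes $t\nu=|R_4|/2$ arcs. Let $V_j$ consist of these neighbours and of $V(F_j)\cap U_j$.

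A uniformly random perfect matching of $F_j$, together with these $\nu$ arcs, is a bijection $\sigma_j\colon V_{j-1}\to V_j$. Let $\sigma_j'$ be a second such bijection, all choices being independent given the graphs, and let $\tau_j=\sigma_j^{-1}\sigma_j'$. Given all the earlier steps, $\tau_j$ has a conjugation invariant distribution, which is always the same up to relabelling.

We need two estimates, both using $e(F_j)\le4K\nu$ and the AM--GM inequality. First, the degrees of any $\nu/2$ vertices on one side of $F_j$ have product at most $(8K)^{\nu/2}$. Hence
\[
\pr(\tau_j\text{ has more than }3N/4\text{ fixed points})\le\frac{2^\nu(8K)^{\nu/2}}{(K/64)^\nu}\le e^{-N}.
\]
Second, given $F_j$, the expected sign of $\tau_j$ is the square of the ratio between the determinant and the permanent of the biadjacency matrix of $F_j$. By Hadamard's inequality the determinant is at most $(4K)^{\nu/2}$ in absolute value, so the expected sign lies between $0$ and $e^{-N}$.

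For an irreducible character $\chi$ of $S_N$, let $\theta_\chi=\ex\chi(\tau_j)/\chi(1)$. Lemma \ref{char} and the bound $\chi(1)\le N^N$ give
\[
|\theta_\chi|\le\chi(1)^{-1/(50\log N)}+e^{-N}\le(1+e^{-N/2})\chi(1)^{-1/(50\log N)},
\]
and so $|\theta_\chi|^{t/2}\le2\chi(1)^{-4}$. Let $\pi_j=\sigma_j\cdots\sigma_1$, $\pi_j'=\sigma_j'\cdots\sigma_1'$ and $\rho_j=\pi_j'\pi_j^{-1}$. Then $\rho_j$ has the same cycle type as $\tau_j\rho_{j-1}$. By conjugation invariance and Schur's lemma, $\ex\chi(\rho_j)=\theta_\chi\ex\chi(\rho_{j-1})$. Expanding the regular character, and treating the trivial and sign characters separately, we get from Lemma \ref{char} that
\[
N!\cdot\pr(\pi_{t/2}=\pi_{t/2}')=\sum_\chi\chi(1)^2\theta_\chi^{t/2}=1+o(1).
\]
Given the graphs, the probability that $\pi_{t/2}=\pi_{t/2}'$ is at least $1/N!$, and it is at least $2/N!$ if $\pi_{t/2}$ takes at most $N!/2$ values. So, with high probability, more than half of the bijections $V_0\to V_{t/2}$ are realised by disjoint paths through the layers. The same holds for the bijections $V_{t/2}\to V_t$. By the pigeonhole principle, every bijection $V_0\to V_t$ is then a composition of two realised bijections, and so is realised itself.

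Let $B$ be a union of $30$ further matchmakers. Let $\Lambda$ consist of $V_0,\dots,V_t$, of $B$, and of another $10t$ matchmakers. Write $V_t=\{x_1,\dots,x_N\}$ and $B=\{x_1',\dots,x_N'\}$. Given $\Lambda'$, use $\Lambda'\setminus\Lambda$ to enlarge each of the last $10t$ matchmakers to a layer of size $N$, and arrange these layers in a sequence between $V_0$ and $B$.

Any two consecutive layers in this sequence span a perfect matching. Indeed, if a set $U$ in one layer violates Hall's condition, then so does the set $U'$ of its non-neighbours in the other layer. Both layers contain matchmakers, so $|U|,|U'|>m$, contrary to \ref{P1}. These matchings form $N$ disjoint paths from $V_0$ to $B$. It remains to route each $x_i$ through $V_t,\dots,V_0$ to the start of the path that ends at $x_i'$.
\end{proof}

\subsection{Embedding the tree}\label{sec:embed}

Fix $G$ satisfying Lemmas \ref{properties} and \ref{virtual}, and let $T\in\TT(n,\Delta)$ be rooted at a vertex of degree at least two. We distinguish three cases. In the first two, we use Lemma \ref{branch} to write $T$ as the union of two subtrees $T^a,T^b$ with a single common vertex, and make that vertex the root. We also choose a set $L$ of leaves of $T^a$, whose set of parents we call $P$, a set $Z\subseteq V$ and a number $\kappa$.

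\medskip\noindent\emph{Case 1: $T$ has at least $(1-\eps/4)n$ leaves.} Let $T^b$ contain between $\eps n/20$ and $\eps n/10$ of the leaves. For each vertex with $x$ leaf children in $T^b$, mark $\min\{x,\beta\}\ge x\beta/\Delta$ of them. This marks at least $\eps\beta n/(20\Delta)\ge9m$ leaves. Let $L$ be the set of all leaves of $T^a$, and put $T_0=T^a-L$, $Z=R_4$ and $\kappa=\eps n/10$.

\medskip\noindent\emph{Case 2: $T$ has more than $\eps n/4$ non-leaves and at least $3N$ leaf parents.} Choose $3N$ leaves with distinct parents, and split $T$ so that each subtree contains at least $N$ of them. Name the subtrees so that $T^a$ has at least $\eps n/8$ non-leaves. Mark $N\ge9m$ of the chosen leaves in $T^b$, and let $L$ consist of $N$ of the chosen leaves in $T^a$. Let $Z$ be a matchmaker disjoint from $\Lambda$, and put $\kappa=N-m$.

Now peel $T^a-L$ in rounds. In each round delete $N$ leaves of the current tree which lie outside $P$ and have distinct parents. Stop after $10t$ rounds, or earlier if no further round is possible, and let $T_0$ be the remaining tree. For each round performed, reserve a new matchmaker disjoint from $\Lambda\cup Z$.

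\medskip\noindent\emph{Case 3: $T$ has more than $\eps n/4$ non-leaves and fewer than $3N$ leaf parents.} Put $T_0=T$ and $P=\emptyset$.

\medskip
We use the virtual matching in Case 3, and also in Case 2 if the peeling stops early. In both situations $T_0$ has fewer than $3N$ leaf parents. Deleting a leaf lowers the number of non-leaves by at most one, so $T_0$ has at least $\eps n/8-11\eta n\ge\eps n/10=200tN$ non-leaves.

Call a vertex of $T_0$ special if it is the root, a leaf parent, a member of $P$, or has at least two non-leaf children. There are fewer vertices of the last kind than leaf parents, so at most $7N$ vertices are special. The other non-leaves have one child each. They form at most $7N$ maximal downward paths, since each such path is followed by a special vertex. Let $j=\lceil\log n\rceil$ and $\ell=2j+11t+2\le12t$. As $(200tN-7N)/\ell-7N\ge N$, we can cut from these paths $N$ disjoint downward paths $Q_1,\dots,Q_N$ with $\ell$ vertices each.

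The embedding takes five steps. Steps 1 and 2 leave at least $10\eta n$ vertices of $T$ unembedded: the set $L$ in Case 1, and otherwise either $10tN$ peeled vertices or $11tN$ vertices of the paths $Q_i$. Thus greedy steps and Lemmas \ref{connect} and \ref{anchor} are available throughout these two steps.

\medskip\noindent\emph{Step 1: the tree $T_0$.} Map the root into a matchmaker that has no other role, and embed $T_0$ greedily from the top down. There is one exception. On reaching $Q_i$, use Lemma \ref{connect} to map its first $2j$ vertices onto a path leading to $x_i$, and map its next vertex to $x_i$. Leave the following $11t$ vertices unembedded, map the last vertex of $Q_i$ to $x_i'$, and continue from there. In effect, the tree passes through the virtual edge $x_ix_i'\in M$. The resulting partial embedding $\varphi$ is safe, and it embeds all of $P$.

\medskip\noindent\emph{Step 2: the tree $T^b$} (Cases 1 and 2). For $U\subseteq V\setminus\varphi(P)$, let $L(U)$ be the set of leaves in $L$ whose parent is mapped into $\Gamma(U)$. We claim that
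\begin{enumerate}[label=(\alph*)]
\item if $|U|\ge m$, then $|L(U)|\ge\kappa$;
\item if $|U|\ge\kappa-m$, then the images of the parents of $L\setminus L(U)$ have at least $|L\setminus L(U)|$ neighbours in $Z$.
\end{enumerate}
Consider Case 1. If $|U|\ge m$, then by \ref{P1} fewer than $k$ vertices of $\varphi(P)$ have no neighbour in $U$. Since $k\Delta\le(1-\eps/2)n$, we get
\[
|L(U)|\ge(1-\eps/4-\eps/10)n-k\Delta\ge\eps n/10 .
\]
If $|U|\ge\kappa-m>2n/\beta$, then by \ref{P2} fewer than $m_0$ vertices of $\varphi(P)$ have no neighbour in $U$. By \ref{P2} again, they expand into $R_4$ by a factor of $4D\ge\Delta$, which gives (b). In Case 2 we have $\kappa-m\ge m$. If $|U|\ge m$, then fewer than $m$ vertices of $\varphi(P)$ have no neighbour in $U$, and each of them accounts for one leaf of $L$. This gives (a), and (b) follows from \ref{P3}.

Let $Y\subseteq V\setminus\varphi(P)$ be a largest set with $|L(Y)|\le|Y|<\kappa$. By (a) we have $|Y|<m$. By the maximality of $Y$,
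\begin{equation}\label{eq:hall}
|L(U)|\ge|U|\qquad\text{for every }U\subseteq V\setminus(\varphi(P)\cup Y)\text{ with }|U|\le\kappa-m .
\end{equation}
Use Lemma \ref{anchor} to embed $T^b$ so that $Y$ is anchored, and let $L^*$ be the set of anchoring leaves.

\medskip\noindent\emph{Step 3: the virtual edges} (if they are used). Exactly $11tN$ vertices of the paths $Q_i$ are unembedded, and the only used vertices of $\Lambda$ are those of $M$. Extend $\Lambda$ by unused vertices to a set $\Lambda'$ of size $(11t+2)N$. In Case 2 we do this avoiding $Z$ and the reserved matchmakers. This is possible, since with $s$ rounds of peeling there are $11tN+(s+1)N$ unused vertices, and only $(s+1)N/30$ of them are to be avoided. By Lemma \ref{virtual} we can replace the edges of $M$ by paths that partition $\Lambda'$. This completes the embedding of $T_0$, and in Case 3 we are done.

\medskip\noindent\emph{Step 4: the peeled vertices} (Case 2). Restore the rounds in reverse order. When $s\ge1$ rounds remain, $(s+1)N$ vertices are unused. Exclude $Z$ and the matchmakers of the $s-1$ rounds to be restored later. This leaves a set of at least $N+m$ vertices, which contains the matchmaker of the current round. The images of the $N$ parents of this round can be matched into this set. Indeed, Hall's condition holds for sets of size at most $m$ by \ref{P3}, and for larger sets by \ref{P1}.

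\medskip\noindent\emph{Step 5: the last leaves} (Cases 1 and 2). Now $T-L$ is embedded, and $Z$ is unused. Let $F$ consist of the unused vertices together with $\varphi(L^*)$, so that $|F|=|L\cup L^*|$. Join a leaf in $L\cup L^*$ to a vertex of $F$ if that vertex is adjacent to the image of its parent. We check Hall's condition in this bipartite graph for a set $U\subseteq F$.

If $|U|\le\kappa-m$, then $U\setminus Y$ has at least $|U\setminus Y|$ neighbours in $L$ by \eqref{eq:hall}, and $U\cap Y$ has at least $|U\cap Y|$ neighbours in $L^*$ because $Y$ is anchored.

If $|U|>\kappa-m$, let $I$ be the set of leaves in $L\cup L^*$ with no neighbour in $U$. By (b), the set $I\cap L$ has at least $|I\cap L|$ neighbours in $Z$. Each leaf in $I\cap L^*$ is joined to its current image, which lies outside $Z$. So $I$ has at least $|I|$ neighbours, all of them in $F\setminus U$. Hence $|U|\le|F|-|I|$, and the right hand side is the number of neighbours of $U$.

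There is therefore a perfect matching between $L\cup L^*$ and $F$. Mapping these leaves according to it gives a copy of $T$ in $G$. Since $T\in\TT(n,\Delta)$ was arbitrary, Theorem \ref{main} follows. \hfill$\square$

\end{document}
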